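\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\diam}{\mathrm{diam}_E(\mathcal{W}_N)}
\newcommand{\up}[1]{\langle #1\rangle}

\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Edit distance for nilrotations and the inverse Ackermann hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Record the visits of a real polynomial of degree $k$, taken modulo $1$, to an interval $[0,\beta)$. We find the asymptotic edit distance between two such codings of length $N$ with the same leading coefficient. For almost every leading coefficient and every $\beta\in(0,1)$, both the maximal and the typical distance are asymptotic to
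\[
\frac{4N\log\log N}{\log N}\quad(k=2),\qquad \frac{2N}{\log^*N}\quad(k=3),\qquad \frac{2N}{\log^{**}N}\quad(k=4),
\]
and each further degree moves one level along the inverse Ackermann hierarchy. For almost every rotation of any nilmanifold of class $k\ge3$, the same hierarchy gives the edit distance per letter up to a bounded power. Thus edit distance detects the nilpotency class, and typical non-abelian nilrotations have edit-distance exponent $1$. It also follows that the classical theorem that these systems are loosely Kronecker has no primitive recursive quantitative form.
\end{abstract}

\section{Introduction}

Feldman \cite{feldman} and Katok \cite{katok} discovered that edit distance governs Kakutani equivalence. An aperiodic ergodic system is equivalent to an irrational rotation, or \textbf{loosely Kronecker}, exactly when most pairs of orbit codings of length $N$ are at edit distance $o(N)$. This property passes to ergodic compact group extensions \cite[Theorem 7.3]{orw}, so it holds for skew shifts and ergodic nilrotations.

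Best and Peres \cite{bp} determined the size of the $o(N)$ for rotations. For a typical rotation of $\T^d$ it is $N^{d/(d+1)+o(1)}$. They asked which exponents occur for other systems, and named nilrotations and diffeomorphisms of tori. We show that for typical non-abelian nilrotations there is no power saving, and we identify the functions that replace it.

The \textbf{edit distance} $\mathrm d_E(w,\tilde w)$ of two words of length $N$ is $N$ minus the length of their longest common subsequence. For $k\ge2$ and irrational $\alpha$, the \textbf{skew shift} of degree $k$ is
\[
T:\T^k\to\T^k,\qquad T(x_1,\dots,x_k)=(x_1+\alpha,\ x_2+x_1,\ \dots,\ x_k+x_{k-1}).
\]
As $x$ varies, $n\mapsto(T^nx)_k$ runs through all polynomials of degree $k$ with leading coefficient $\alpha/k!$, reduced modulo $1$. Given $\beta\in(0,1)$, put $\xi_n(x):=\mathbf 1_{[0,\beta)}((T^nx)_k)$ and $\xi_{[0,N)}(x):=(\xi_n(x))_{0\le n<N}$. In the notation of \cite{bp}, $\mathcal W_N$ is the set of these words, and
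\[
d_N(x,y):=\mathrm d_E\bigl(\xi_{[0,N)}(x),\xi_{[0,N)}(y)\bigr),\qquad \diam:=\max_{x,y}d_N(x,y).
\]

The \textbf{inverse Ackermann hierarchy} is defined by
\[
\lambda_2(t):=\log t,\qquad \lambda_{j+1}(t):=\min\{i\ge0:\lambda_j^{\circ i}(t)\le1\},
\]
where $f^{\circ i}$ is the $i$th iterate of $f$. So $\lambda_3=\log^*$, $\lambda_4=\log^{**}$, and so on. We assume that the partial quotients of $\alpha$ satisfy
\begin{equation}\label{dioph}
a_1+\dots+a_m=m^{1+o(1)}.
\end{equation}
This holds for almost every $\alpha$ and for every badly approximable $\alpha$.

\begin{introtheorem}\label{thm:skew}
Let $k\ge2$, let $\alpha$ satisfy \eqref{dioph}, and let $\beta\in(0,1)$. For every $x\in\T^k$ and almost every $y\in\T^k$, as $N\to\infty$,
\[
d_N(x,y)\ \sim\ \diam\ \sim\
\begin{cases}
\dfrac{4N\log\log N}{\log N}&\text{if }k=2,\\[3mm]
\dfrac{2N}{\lambda_k(N)}&\text{if }k\ge3.
\end{cases}
\]
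\end{introtheorem}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item The constants $4$ and $2$ depend on neither $\alpha$ nor $\beta$. They come from an optimal stopping problem; see Section~\ref{sec:heur}.
\item In degree $3$, matching all but a fraction $1/m$ of the letters requires words whose length is a tower of exponentials of height $(2+o(1))m$.
\end{enumerate}

\begin{introcorollary}\label{cor:pr}
Take $\alpha=\sqrt2$ and $\beta=1/2$. Let $N(k,m)$ be the least $N$ for which $\diam\le N/m$ in degree $k$. Then $N(k,m)$ is finite, but no primitive recursive function of $(k,m)$ bounds it.
\end{introcorollary}

\subsection{Rotations of nilmanifolds}

Let $G$ be a connected, simply connected nilpotent Lie group of class $k$, let $\Gamma$ be a lattice in $G$, and give $X=G/\Gamma$ a Riemannian metric. Each $a\in G$ defines a \textbf{nilrotation} $Tx=ax$. For a map $\xi$ from $X$ to a finite alphabet, let $\partial_\delta$ be the set of centers of open $\delta$-balls on which $\xi$ is not constant. We call $\xi$ a \textbf{regular coding} if $\partial_\delta$ has measure $O(\delta)$, as it does for partitions with piecewise smooth boundaries. The \textbf{mesh} of $\xi$ is the largest diameter of a level set. Define $d_N$ and $\mathcal W_N$ using $\xi_n(x):=\xi(T^nx)$.

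\begin{introtheorem}\label{thm:nil}
Let $X=G/\Gamma$ have class $k\ge2$. For almost every $a\in G$ and every regular coding of sufficiently small mesh, there are $c,C>0$ with the following property. For every $x$, almost every $y$, and all large $N$,
\begin{alignat*}{2}
\frac{N}{(\log N)^{C}}\ &\le\ d_N(x,y)\ \le\ \diam\ \le\ \frac N{(\log\log N)^{c}}&\qquad&\text{if }k=2,\\
\frac{N}{\lambda_k(N)^{C}}\ &\le\ d_N(x,y)\ \le\ \diam\ \le\ \frac N{\lambda_k(N)^{c}}&&\text{if }k\ge3.
\end{alignat*}
\end{introtheorem}

In both theorems, all four edit-distance exponents of \cite{bp} equal $1$. This answers the question above for typical nilrotations; we do not treat exceptional ones. The ranges in Theorem~\ref{thm:nil} are eventually disjoint for distinct $k$, so two typical codings reveal the class of $G$.

\subsection{Related work}

To our knowledge, the only upper bound previously available for these systems was $o(N)$; see \cite{katok,orw}, and \cite{lind} for affine maps. The lower bound of \cite[Section 5]{bp}, which uses the probability that two codings coincide, gives only exponents below $1$ when word complexity is polynomial.

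Our upper bounds match part of the two words and recurse on the rest. This idea goes back to \cite{katok,orw}. It was used quantitatively by Blikstad \cite{blikstad} for the Thue--Morse word and by Best and Peres \cite{bpsub} for primitive substitutions. Our lower bounds sort matched pairs by their distance, a device introduced by Ratner \cite{ratner} and developed in \cite{kdlr,kvw} to show that certain systems are not loosely Kronecker. Here the sorting is carried out at each level of the nilpotent tower in turn, and it shows that the recursive matching is asymptotically optimal. The functions $\lambda_k$ are familiar from data structures \cite{tarjan} and Davenport--Schinzel sequences \cite{hs}.

\section{Organization and Heuristics}\label{sec:heur}

\subsection{Organization}

Section~\ref{sec:back} collects the tools. The upper bounds of Theorem~\ref{thm:skew} are in Section~\ref{sec:upper}. Section~\ref{sec:lemmas} contains the counting estimate that produces the hierarchy, and Section~\ref{sec:lower} uses it to finish the proofs of Theorem~\ref{thm:skew} and Corollary~\ref{cor:pr}. Theorem~\ref{thm:nil} is proved in Section~\ref{sec:nil}, and Section~\ref{sec:open} lists some questions.

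\subsection{Heuristics}

\noindent\textbf{Accept or retry.} Suppose two orbits have been aligned so that their first $k-1$ coordinates nearly agree. The difference $\theta$ of their last coordinates then drifts slowly around the circle, and the codings disagree at rate $2\|\theta\|$ when $\theta$ is small. On each stretch we may accept this rate. We may instead give up the alignment and start again inside the stretch, which yields a fresh $\theta$.

Since $2\|\theta\|$ is uniform on $[0,1]$, this is the Cayley--Moser stopping problem \cite{moser}. With $J$ trials its optimal cost is $\Phi^{\circ J}(1)\sim2/J$, where
\begin{equation}\label{Phi}
\Phi(v):=\int_0^1\min\{u,v\}\,du=v-\frac{v^2}2,\qquad \frac1{\Phi(v)}=\frac1v+\frac1{2-v}\qquad(0<v\le1).
\end{equation}

\noindent\textbf{The number of trials.} For $k=2$, a trial shortens the stretch by a factor $K$ and costs about $1/K$ per letter. Keeping the total $J/K$ below $1/J$ requires $K\approx J^2$, which leaves room for $J\approx\log N/(2\log\log N)$ trials. For $k\ge3$, on a stretch of length $L$ the first $k-1$ coordinates can be aligned only to within a negative power of $\lambda_{k-1}(L)$. So $\theta$ stays nearly constant only for a time that is a power of $\lambda_{k-1}(L)$. Each trial therefore applies $\lambda_{k-1}$ to the available length, and $J\approx\lambda_k(N)$.

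\section{Background material}\label{sec:back}

Until Section~\ref{sec:nil}, we work under the hypotheses of Theorem~\ref{thm:skew}. The positive constants $c,C$ may change from line to line and depend only on $k,\alpha,\beta$. We write $\|u\|$ for the distance from $u$ to $\Z$, and $\ee(u):=\exp(2\pi iu)$.

\subsection{Continued fractions}

For almost every $\alpha$ and every $\gamma\in(0,1)$, we have $a_m\le m^2$ eventually, and $\sum_{i\le m}a_i^{1-\gamma}=O(m)$ by the ergodic theorem. This gives \eqref{dioph} almost everywhere.

A \textbf{denominator} is the denominator $q_m$ of a convergent of $\alpha$. For a denominator $q$,
\begin{equation}\label{best}
\|h\alpha\|>\frac1{2q}\qquad(0<|h|<q),
\end{equation}
and every closed arc of length $2/q$ contains a point $h\alpha$ with $0\le h<q$; see \cite{khintchine} and \cite[Section 3]{bp}. Put $\chi(q_m):=q_m/q_{m-1}\le a_m+1$. For $t>1$ let $\up t$ be the least denominator that is at least $t$, so that $t\le\up t\le\chi(\up t)\,t$. Denominators grow at least exponentially, so \eqref{dioph} gives
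\begin{equation}\label{jumps}
\sum_{1<q\le\up t}\chi(q)\le(\log t)^{1+o(1)},
\end{equation}
where $q$ runs over denominators. Together with \eqref{best}, this yields
\begin{equation}\label{type}
\|h\alpha\|\ge\frac c{h\log^2(h+1)}\qquad(h\ge1).
\end{equation}
By \eqref{jumps} and the inequality of arithmetic and geometric means, any set $\mathcal Q$ of $O(\log N/\log\log N)$ denominators in $(1,\up{N^2}]$ satisfies
\begin{equation}\label{product}
\prod_{q\in\mathcal Q}\chi(q)=N^{o(1)}.
\end{equation}

\subsection{Iterated logarithms}

Each $\lambda_j$ is nondecreasing and unbounded, and $\lambda_{j+1}(t)=1+\lambda_{j+1}(\lambda_j(t))$ for $t>1$. Induction on $j$ gives $\lambda_j(t)\le\lceil t\rceil-1$, and then $\lambda_{j+1}(t)\le\lceil\lambda_j(t)\rceil\le\lceil\log t\rceil$. Hence, for fixed $B\ge1$ and large $t$,
\begin{equation}\label{powers}
\lambda_j(t^B)\le\lambda_j(t)+1\quad(j\ge3),\qquad \lambda_j(t^B)\le2B\lambda_j(t)\quad(j\ge2).
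\end{equation}

\begin{lemma}\label{lem:iter}
Let $j\ge2$ and $B\ge1$, and suppose $\lambda_j(t)^{1/B}\le f(t)\le\lambda_j(t)^B$ for all large $t$. There is $w_0$ such that, uniformly for $t\ge w\ge w_0$, the least $I$ with $f^{\circ I}(t)<w$ equals $\lambda_{j+1}(t)-\lambda_{j+1}(w)+O(1)$.
\end{lemma}

\begin{proof}
Put $t_i:=f^{\circ i}(t)$ and $u_i:=\lambda_j^{\circ i}(t)$. Suppose $t_i\ge w_0$ and $u_i^{1/(2B)}\le t_i\le u_i^{2B}$. If $w_0$ is large, then so is $u_{i+1}$, and by \eqref{powers} it is within a factor $4B$ of $\lambda_j(t_i)$. Thus $u_{i+1}^{1/2}\le\lambda_j(t_i)\le u_{i+1}^2$, and the comparison between $t_i$ and $u_i$ passes to $i+1$. So $I$ is finite, and \eqref{powers} gives $\lambda_{j+1}(t_{I-1})=\lambda_{j+1}(t)-I+O(1)$. Finally, $t_{I-1}\ge w$ and $\lambda_j(t_{I-1})<w^B$, whence $\lambda_{j+1}(t_{I-1})=\lambda_{j+1}(w)+O(1)$.
\end{proof}

\subsection{Polynomials modulo one}

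\begin{lemma}\label{lem:weyl}
Let $P$ be a real polynomial of degree $k$ with leading coefficient $\alpha/k!$, and let $\E$ denote the average over $0\le n<L$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For arcs $I,I'$ and integers $1\le h\le L^c$,
\[
\E\,\mathbf 1_I(P(n))=|I|+O(L^{-c}),\qquad \E\,\mathbf 1_I(P(n))\mathbf 1_{I'}(P(n+h))=|I||I'|+O(L^{-c}).
\]
\item Let $F(u):=\mathbf 1_{[0,\beta)}(u)\ee(-u)$ on $\T$. For every real polynomial $R$ of degree less than $k$,
\[
\E\,F(P(n))\ee(R(n))=\Bigl(\int_\T F\Bigr)\,\E\,\ee(R(n))+O(L^{-c}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ have degree $j\in[1,k]$ and leading coefficient $\nu\alpha/j!$, where $\nu\in\Z$ and $0<|\nu|\le L^{1/8}$. Dirichlet's theorem approximates this coefficient within $1/(q\sqrt L)$ by a reduced fraction $b/q$ with $q\le\sqrt L$, and \eqref{type} forces $q\ge cL^{1/8}$. Weyl's inequality \cite[Lemma 2.4]{vaughan} then gives $\E\,\ee(S(n))=O(L^{-c})$.

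For $(\nu,\nu')\ne(0,0)$, the polynomial $\nu P(n)+\nu'P(n+h)$ has leading coefficient $(\nu+\nu')\alpha/k!$, or $\nu'h\alpha/(k-1)!$ when $\nu+\nu'=0$. So (a) follows from the Erd\H os--Tur\'an--Koksma inequality \cite[Chapter 2]{kn}.

For (b), replace $F$ by its Fej\'er mean of order $H$, a small power of $L$. The two differ by $O(H^{-1/2})$ outside the $H^{-1/2}$-neighborhood of $\{0,\beta\}$, so by (a) the average changes by $O(L^{-c})$. Now apply the first paragraph to $\nu P+R$ for $0<|\nu|\le H$.
\end{proof}

\subsection{Matchings}

Fix $x,y$. A \textbf{point} $p=(n,m)\in\Z^2$ has \textbf{shift} $s(p):=n-m$. It is a \textbf{mismatch} if $\xi_n(x)\ne\xi_m(y)$. We abbreviate $(n+h,m+h)$ to $p+h$, and call $\{p+h:0\le h<L\}$ a \textbf{segment} of length $L$.

A \textbf{matching} is a subset of $[0,N)^2$ whose points can be listed so that both coordinates strictly increase. The total variation of the shift along a matching is at most $2N$. An \textbf{optimal matching} is a largest matching without mismatches. It has $N-\Delta$ points, where $\Delta=d_N(x,y)$. Since it skips only $\Delta$ indices in each coordinate, it is a union of at most $2\Delta+1$ segments, its shifts satisfy $|s|\le\Delta$, and their total variation is at most $2\Delta$; compare \cite[Section 5]{bp}.

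A \textbf{run} of a matching is a maximal set of successive points with a common shift. Its \textbf{hull} is the shortest segment containing it. The hulls of distinct runs project to disjoint intervals of first coordinates, so their total length is at most $N$.

Define
\[
D(p):=T^nx-T^my\in\T^k,\qquad r_j(p):=\max_{i\le j}\|D_i(p)\|.
\]
Then $D_1(p)=x_1-y_1+s(p)\alpha$ depends only on the shift, and
\begin{equation}\label{diff}
D_j(p+1)=D_j(p)+D_{j-1}(p)\qquad(2\le j\le k).
\end{equation}
On a segment of length $L$ with $r_1=\delta>0$, the values of $D_2$ lift to a real progression of step $\pm\delta$. This progression meets at most $L\delta+2$ lifts of an arc $I$, in at most $|I|/\delta+1$ terms each. Applying this to $I$ and to its complement, we find that on such a segment
\begin{equation}\label{linear}
\#\{D_2\in I\}\le(|I|+\delta)(L+2/\delta),\qquad \#\{D_2\in I\}=|I|L+O(\delta L+1/\delta).
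\end{equation}

\begin{lemma}\label{lem:code}
Consider a segment of length $L$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $D_k=\theta+O(1/L)$ throughout, then it contains at most $(2\|\theta\|+CL^{-c})L$ mismatches.
\item If it contains no mismatch, then the average of $r_k$ over it is at most $CL^{-c}$.
\end{enumerate}
Consequently, an optimal matching $M$ satisfies
\begin{equation}\label{mean}
\sum_{p\in M}r_k(p)\le CN\Bigl(\frac{2\Delta+1}N\Bigr)^{c}.
\end{equation}
\end{lemma}

\begin{proof}
Let $P(h)$ and $Q(h)$ be real polynomials with leading coefficient $\alpha/k!$ that represent the last coordinates of the two orbits along the segment. In (a), a mismatch places $P(h)$ in one of two fixed arcs of length $\|\theta\|+O(1/L)$, and Lemma~\ref{lem:weyl}(a) applies.

In (b), put $R:=Q-P$. Since the codings agree, $F(P(h))=F(Q(h))\ee(R(h))$ for $0\le h<L$. As $\int F\ne0$, Lemma~\ref{lem:weyl}(b) gives $\E\,\ee(R(h))=1+O(L^{-c})$. Taking real parts shows that the average of $\|D_k\|=\|R\|$ is $O(L^{-c})$. By \eqref{diff}, $r_k(p)\le2^k\sum_{0\le i<k}\|D_k(p+i)\|$, and (b) follows.

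Summing (b) over the segments of $M$ and using H\"older's inequality gives \eqref{mean}.
\end{proof}

\section{Upper bounds via accept-or-retry}\label{sec:upper}

Write $\phi_k(N):=\diam/N$ for degree $k$. A segment of length $\ell$ determines two subwords, and their edit distance is at most $\ell\phi_k(\ell)$. It is also at most the number of mismatches on the segment. We combine these two bounds using the subadditivity of edit distance under concatenation. Note that $\Phi$ is nondecreasing and $1$-Lipschitz on $[0,1]$, and that $\Phi^{\circ J}(1)\le2/(J+2)$ by \eqref{Phi}.

\begin{proposition}\label{prop:up2}
We have $\phi_2(N)\le(4+o(1))\log\log N/\log N$.
\end{proposition}

\begin{proof}
Put $\psi(t):=\sup_{L\ge t}\phi_2(L)$. We first show that for a denominator $q\ge42$, for $L\ge q$, and for $0\le v\le1/2$,
\begin{equation}\label{rec2}
\phi_2(L)\le\frac{v^2}2+(1-v)\psi(q/7)+C\Bigl(\frac qL+q^{-c}\Bigr).
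\end{equation}
Given $x,y$, choose a shift $0\le s<q$ with $D_1\in[1/q,3/q]$. At a cost of $s$, we restrict to the segment of length $L-s$ starting at $(s,0)$. Accept its points with $2\|D_2\|\le v$.

By \eqref{linear} there are $(1-v)L+O(q+L/q)$ rejected points. They form maximal segments which, apart from the first and the last, have length at least $q/6-1\ge q/7$. So they cost at most $(1-v)\psi(q/7)L+O(q+L/q)$.

To count the accepted mismatches, cut the whole segment into pieces of length $\lceil\sqrt q\rceil$ and a remainder. On each piece $D_2$ varies by $O(q^{-1/2})$. Applying Lemma~\ref{lem:code}(a) to the pieces that contain an accepted point bounds the count by
\[
\sum_{p:\ 2\|D_2(p)\|\le v+Cq^{-1/2}}2\|D_2(p)\|+O(q+Lq^{-c}).
\]
By \eqref{linear} this is at most $v^2L/2+O(q+Lq^{-c})$, which proves \eqref{rec2}.

Let $\Psi(u):=\min_{0\le v\le1/2}(v^2/2+(1-v)u)$. This function is nondecreasing and $1$-Lipschitz, agrees with $\Phi$ on $[0,1/2]$, and has $\Psi^{\circ2}(1)<1/2$. Fix $\gamma\in(0,1)$ and put
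\[
K:=\log^2N,\qquad J:=\Bigl\lfloor(1-\gamma)\frac{\log N}{\log K}\Bigr\rfloor,\qquad u_0:=\up{\exp((\log\log N)^2)},\qquad u_{i+1}:=\up{Ku_i}.
\]
For large $N$ we have $u_J\le N$: otherwise, by \eqref{product}, the first $u_i$ to exceed $N$ would be at most $K^JN^{o(1)}<N$. By \eqref{rec2}, $\psi(u_{i+1}/7)\le\Psi(\psi(u_i/7))+C/K$. Therefore
\[
\phi_2(N)\le\Psi^{\circ J}(1)+CJ/K\le(2+o(1))/J.
\]
Now let $\gamma\downarrow0$.
\end{proof}

The next lemma turns a good matching in degree $k-1$ into one trial in degree $k$.

\begin{lemma}\label{lem:trial}
Let $k\ge3$. There is a constant $B\ge1$ such that $\phi_{k-1}(N)\le\ell^{-B}$ and $N\ge\ell^B$ imply
\[
\phi_k(N)\le\Phi(\phi_k(\ell))+C\ell^{-c}.
\]
\end{lemma}

\begin{proof}
Given $x,y\in\T^k$, take an optimal matching in degree $k-1$ for the initial points
\[
(x_1,\dots,x_{k-1})\quad\text{and}\quad(y_1,\dots,y_{k-2},\,y_{k-1}+\ell^{-2}).
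\]
Translation in the last coordinate commutes with the skew shift. So \eqref{mean} shows that the sum of $\|D_{k-1}-\ell^{-2}\|$ over this matching is at most $CN\ell^{-cB}$, where $D$ refers to $x,y$.

Cut the matching into segments of length $\ell^2$ and discard the remainders. Discard also every segment containing a point with $\|D_{k-1}-\ell^{-2}\|>\ell^{-4}$. If $B$ is large, then $N-O(N/\ell)$ points remain.

On a remaining segment with first point $p$, \eqref{diff} gives $D_k(p+h)=\theta+h\ell^{-2}+O(\ell^{-2})$, where $\theta=D_k(p)$. Split this segment into $\ell$ pieces of length $\ell$. By Lemma~\ref{lem:code}(a), the $i$th piece costs at most
\[
\ell\min\bigl\{2\|\theta+i/\ell\|+C\ell^{-c},\ \phi_k(\ell)\bigr\}.
\]
The average of this minimum over $0\le i<\ell$ is a Riemann sum, and is at most $\Phi(\phi_k(\ell))+C\ell^{-c}$.
\end{proof}

\begin{proposition}\label{prop:upk}
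For $k\ge3$, we have $\phi_k(N)\le(2+o(1))/\lambda_k(N)$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:up2} or by induction, $\phi_{k-1}(L)\le\lambda_{k-1}(L)^{-1/2}$ for large $L$. So Lemma~\ref{lem:trial} applies at length $L$ with $\ell=f(L):=\lfloor\lambda_{k-1}(L)^{1/(2B)}\rfloor$. Let $w:=\lambda_k(N)^{3/c}$, with $c$ as in that lemma. By Lemma~\ref{lem:iter}, the first $J=(1-o(1))\lambda_k(N)$ iterates of $f$ at $N$ are at least $w$. Hence
\[
\phi_k(N)\le\Phi^{\circ J}(1)+CJw^{-c}\le(2+o(1))/\lambda_k(N).\qedhere
\]
\end{proof}

\section{Counting lemmas for lower bounds}\label{sec:lemmas}

We now bound the number of points at which an arbitrary matching can bring two orbits close together. We begin with a single segment.

\begin{lemma}\label{lem:segment}
Let $3\le j\le k$, $0<\sigma\le\tau\le1$, and $v\ge0$. A segment of length $L$ contains at most $(v+C\tau^c)(L+C\sigma^{-2})$ points with $\sigma\le r_{j-1}\le\tau$ and $2\|D_j\|\le v$.
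\end{lemma}

\begin{proof}
We may assume that $\tau$ is small. For each such point $p$, we find a real $H\in[1,C\sigma^{-2}]$ such that at most $(v+C\tau^c)H$ integers $h\in[0,H)$ satisfy $2\|D_j(p+h)\|\le v$. Covering the points from left to right by disjoint intervals of this kind proves the lemma.

Let $\delta_i\in[-\frac12,\frac12]$ represent $D_i(p)$. By \eqref{diff}, $D_j(p+h)$ is represented by
\[
g(h):=\sum_{i=0}^{j-1}\binom hi\delta_{j-i}=\sum_{i=0}^{j-1}b_ih^i,
\]
and $\max_{i\ge1}|b_i|$ is comparable to $r_{j-1}(p)$. Put $Q:=\tau^{-1/(2k)}$ and choose $H>0$ with $\max_{i\ge1}|b_i|H^i=Q$. Then $c\tau^{-1/k}\le H\le CQ/\sigma\le C\sigma^{-2}$.

The standard estimate for polynomial oscillatory integrals \cite[Theorem 7.3]{vaughan} gives
\[
\Bigl|\int_0^1\ee(\nu g(Hu))\,du\Bigr|\le C(|\nu|Q)^{-1/k}\qquad(\nu\in\Z\smallsetminus\{0\}).
\]
By the Erd\H os--Tur\'an inequality, the set of real $h\in[0,H)$ with $2\|g(h)\|\le v$ has measure at most $(v+CQ^{-1/k})H$. It consists of $O(Q)$ intervals, since $g$ has at most $k$ monotone pieces and oscillation $O(Q)$ on $[0,H]$. So it contains at most $(v+CQ^{-1/k}+CQ/H)H$ integers, and $Q/H\le C\tau^{1/(2k)}$.
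\end{proof}

The rest of this section uses only the inequalities $r_1\le\dots\le r_k\le1/2$ and the following properties, valid for $t\ge2$ and $0<\sigma,\eta\le1$.
\begin{enumerate}[label=(P\arabic*)]
\item Distinct shifts of points with $r_1\le1/t$ differ by at least $ct/\log^2t$. Hence a matching on which $r_1\le1/t$ has at most $1+CNt^{-1}\log^2t$ runs.
\item A segment of length $L$ has at most $C\eta^c(L+\sigma^{-1})$ points with $r_2\le\eta$ and $r_1\ge\sigma$.
\item For $3\le j\le k$, it has at most $C\eta^c(L+\sigma^{-2})$ points with $r_j\le\eta$ and $r_{j-1}\ge\sigma$.
\item For fixed $p$ and $x$, the set of $y$ with $r_1(p)\le\sigma$ and $r_2(p)\le\eta$ has measure at most $C\sigma\eta$.
\end{enumerate}
They follow, respectively, from \eqref{type}, \eqref{linear}, Lemma~\ref{lem:segment}, and the uniform distribution of $D(p)$ for uniform $y$.

The next proposition is the source of the hierarchy.

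\begin{proposition}\label{prop:ladder}
Let $2\le j\le k$, $0<\eta\le1$, and $3\le t\le N^{4^{2-j}}$. For all $x,y$ and every matching $M\subset[0,N)^2$,
\[
\#\{p\in M:\ r_j(p)\le\eta,\ r_{j-1}(p)\ge1/t\}\ \le\ C\eta^c\lambda_j(t)^3N.
\]
\end{proposition}

\begin{proof}
Let $j=2$. For each power of two $\delta\in[1/t,1/2]$, the points of $M$ with $\delta/2<r_1\le\delta$ form a matching with at most $1+CN\delta\log^2t$ runs. Apply (P2) to their hulls. Since $1/\delta\le N$, at most $C\eta^cN\log^2t$ of these points have $r_2\le\eta$. There are $O(\log t)$ values of $\delta$.

Now let $j\ge3$, and assume the result for $j-1$ with exponent $c'$. We may suppose that $\eta$ is small and that $t\ge1/\eta$. Put $B:=\max\{1,6/c'\}$ and
\[
t_1:=t,\qquad t_{i+1}:=\max\{\lambda_{j-1}(t_i)^B,\ 1/\eta\}.
\]
By Lemma~\ref{lem:iter}, this sequence decreases to $1/\eta$ in $O(\lambda_j(t))$ steps. So it suffices to show, for each $i$, that at most $C\eta^cN$ points of $M$ satisfy
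\[
r_j\le\eta\quad\text{and}\quad1/t_i\le r_{j-1}\le1/t_{i+1}.
\]

Those with $r_1\ge t_i^{-4}$ also have $r_{j-2}\ge t_i^{-4}$. By the induction hypothesis and \eqref{powers}, their number is at most
\[
Ct_{i+1}^{-c'}\lambda_{j-1}(t_i^4)^3N\le Ct_{i+1}^{-c'/2}N\le C\eta^{c'/2}N.
\]
The others form a matching with at most $1+CNt_i^{-2}$ runs, by (P1). Applying (P3) to the hulls, with $\sigma=1/t_i$, bounds their number by
\[
C\eta^c\bigl(N+t_i^2(1+CNt_i^{-2})\bigr)\le C\eta^cN.\qedhere
\]
\end{proof}

The only pairs that we must exclude are those admitting an unusually good alignment at the largest scale.

\begin{lemma}\label{lem:typical}
There is a constant $B$ such that the following hold for every $x$ and almost every $y$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For each rational $\gamma\in(0,1]$, the square $[0,N)^2$ has $o(N)$ points with
\[
|s|\le N(\log N)^{\gamma-1},\qquad r_1\le1/N,\qquad r_2\le(\log N)^{-2\gamma}.
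\]
\item Uniformly over matchings in $[0,N)^2$, the number of points with $r_2\le(\log N)^{-B}$ is $o(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_i$ be the union of the sets in (a) over $2^i\le N<2^{i+1}$. There are $O(4^ii^{\gamma-1})$ candidate points. By (P4), each lies in $Y_i$ with probability $O(2^{-i}i^{-2\gamma})$ for uniform $y$. So $\sum_i2^{-i}|Y_i|$ has finite expectation, and (a) follows.

For (b), the points with $r_1\ge1/N$ are handled by Proposition~\ref{prop:ladder} with $j=2$ and $t=N$. The others are handled by (a) with $\gamma=1$.
\end{proof}

\section{Sharp lower bounds for typical orbits}\label{sec:lower}

Fix a pair $x,y$ satisfying Lemma~\ref{lem:typical}. For each $N$, let $M$ be an optimal matching and $\Delta:=d_N(x,y)$. Put
\[
\eps:=\frac{2\log\log N}{\log N}\quad(k=2),\qquad \eps:=\frac1{\lambda_k(N)}\quad(k\ge3),\qquad t_*:=\exp(\log^2\eps).
\]
Then $t_*=N^{o(1)}$, while $t_*$ eventually exceeds every power of $1/\eps$. Section~\ref{sec:upper} gives $\Delta\le3\eps N$ for large $N$. Our goal is $\Delta\ge(2-o(1))\eps N$.

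\subsection{Reduction to the stopping problem}

\begin{lemma}\label{lem:most}
If $t=t(N)\ge3$ and $\lambda_k(t)=\eps^{-o(1)}$, then all but $o(N)$ points of $M$ satisfy $r_k\le\eps^c$ and $r_{k-1}<1/t$.
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{mean} and Markov's inequality. By \eqref{powers}, the hypothesis forces $t=N^{o(1)}$. So the second follows from Proposition~\ref{prop:ladder} with $j=k$ and $\eta=\eps^c$.
\end{proof}

Next we show that $M$ must pay for mismatches one at a time.

\begin{lemma}\label{lem:pay}
Suppose $M'\subset M$ has $N-o(N)$ points and $r_{k-1}\le1/t_*$ on $M'$. For each fixed $\Lambda>0$,
\[
\Sigma:=\sum_{p\in M'}\min\{2\|D_k(p)\|,\ \Lambda\eps\}\ \le\ \Delta+o(\eps N).
\]
\end{lemma}

\begin{proof}
Divide the first coordinates $[0,N)$ into windows of length $W:=\lfloor t_*^{1/(4k)}\rfloor$ and a remainder. Call a window \emph{good} if the points of $M'$ over it form a nonempty set with a single shift. By (P1), $M'$ has $O(Nt_*^{-1/2})$ runs, so all but $o(N)$ of its points lie over good windows.

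For $n$ in a good window with shift $s$, put $p_n:=(n,n-s)$. By \eqref{diff}, $D_k(p_n)=\theta+O(1/W)$, where $\theta$ depends only on the window. The symmetric difference of $[0,\beta)$ and its translate by $\theta$ has measure $2\min\{\|\theta\|,\|\beta\|\}$. So for large $N$ we can choose a union $\Omega$ of boundedly many arcs, depending on the window, such that
\[
\min\{2\|\theta\|,\Lambda\eps\}-O(1/W)\le|\Omega|\le\Lambda\eps
\]
and $p_n$ is a mismatch whenever $(T^nx)_k\in\Omega$. Mark these $n$. By Lemma~\ref{lem:weyl}(a), at least $\Sigma-o(\eps N)$ indices are marked.

Fix $\gamma>0$. By the same lemma, the number of marked pairs in a common window at distance at most $\gamma/\eps$ is at most
\[
N(\gamma/\eps)(\Lambda^2\eps^2+CW^{-c})\le2\gamma\Lambda^2\eps N.
\]
Unmark the smaller index of each such pair. An interval of length $l$ inside a window now contains at most $1+l\eps/\gamma$ marks.

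Every mark lies in the set $U$ of indices $n$ in good windows with $p_n\notin M$, and $|U|\le N-|M'|=o(N)$. Split $U$ into maximal intervals within each window. An interval that does not touch an end of its window lies between two points of $M$ with the same shift. If $M$ used all of its first coordinates, then monotonicity would force $M$ to use them with that shift, which is impossible. So each such interval contains a first coordinate skipped by $M$, and there are at most $\Delta+2N/W$ intervals in all. Counting marks gives
\[
\Sigma-o(\eps N)-2\gamma\Lambda^2\eps N\le\Delta+2N/W+|U|\eps/\gamma.
\]
Let $N\to\infty$ and then $\gamma\downarrow0$.
\end{proof}

\begin{lemma}\label{lem:stop}
Let $M'$ be as in Lemma~\ref{lem:pay}, partitioned into $M_1,\dots,M_J$, where $J\le(\kappa+o(1))/\eps$ for a constant $\kappa>0$. Put $R_i:=N-|M_1|-\dots-|M_{i-1}|$. Suppose that for each fixed $\Lambda>0$ there are $E_i\ge0$ with $\sum_iE_i=o(N)$ such that
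\begin{equation}\label{onetrial}
\#\{p\in M_i:2\|D_k(p)\|\le v\}\le vR_i+E_i\qquad(0\le v\le\Lambda\eps,\ 1\le i\le J).
\end{equation}
Then $\Delta\ge(2/\kappa-o(1))\eps N$.
\end{lemma}

\begin{proof}
Put $v_{J+1}:=\Lambda\eps$ and $v_i:=\Phi(v_{i+1})$. Integrating \eqref{onetrial} over $0\le v\le v_{i+1}$ gives
\begin{align*}
\sum_{p\in M_i}\min\{2\|D_k(p)\|,v_{i+1}\}&\ge(R_i-R_{i+1})v_{i+1}-\tfrac12R_iv_{i+1}^2-E_iv_{i+1}\\
&=R_iv_i-R_{i+1}v_{i+1}-E_iv_{i+1}.
\end{align*}
Sum over $i$. Since $v_{i+1}\le\Lambda\eps$ and $R_{J+1}=o(N)$, Lemma~\ref{lem:pay} yields $\Delta\ge Nv_1-o(\eps N)$. By \eqref{Phi}, $1/v_1\le1/(\Lambda\eps)+J/(2-\Lambda\eps)$. Let $N\to\infty$ and then $\Lambda\to\infty$.
\end{proof}

In both applications, the sets $M_i$ correspond to disjoint ranges of $r_1$, which depends only on the shift. So each run of $M_{\le i}:=M_1\cup\dots\cup M_i$ lies in a single one of these sets. Hulls have disjoint projections, and therefore
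\begin{equation}\label{hulls}
\text{the runs of $M_{\le i}$ that lie in $M_i$ have hulls of total length at most $R_i$.}
\end{equation}

\subsection{The case $k\ge3$}\label{sec:lowk}

For a large constant $B$, put $t_1:=N^{4^{-k}}$ and $t_{i+1}:=\lambda_{k-1}(t_i)^B$. Stop at the first $J$ with $t_{J+1}<t_*$. Lemma~\ref{lem:iter} gives $J\le(1+o(1))/\eps$. Let $M_i$ consist of the points of $M$ with
\begin{equation}\label{levels}
1/t_{i-1}<r_1\le1/t_i\qquad\text{and}\qquad t_i^{-1/8}\le r_{k-1}\le1/t_*,
\end{equation}
omitting the first inequality when $i=1$.

We claim that these sets cover all but $o(N)$ points of $M$. We have $\lambda_k(t_J)\le1+\lambda_k(t_*)=O(\log^2\eps)$. So by Lemma~\ref{lem:most}, all but $o(N)$ points satisfy $r_1\le r_{k-1}<1/t_J\le1/t_*$. It remains to count the points in the $i$th range of $r_1$ with $r_{k-1}<t_i^{-1/8}$. For $i=1$ there are $o(N)$ of them by Lemma~\ref{lem:typical}(b), since $r_2\le r_{k-1}$. For $i\ge2$ they satisfy $r_{k-2}\ge r_1>1/t_{i-1}$. Proposition~\ref{prop:ladder} with $j=k-1$ bounds their number by
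\[
Ct_i^{-c/8}\lambda_{k-1}(t_{i-1})^3N=Ct_i^{-c/8+3/B}N.
\]
For $B$ large, this is at most $CNt_*^{-c/16}$. The sum over $i\le J$ is $o(N)$, as claimed.

By (P1), $M_{\le i}$ has at most $CNt_i^{-1/2}$ runs. Apply Lemma~\ref{lem:segment}, with $j=k$ and the bounds on $r_{k-1}$ in \eqref{levels}, to the hulls in \eqref{hulls}. This gives
\[
\#\{p\in M_i:2\|D_k(p)\|\le v\}\le(v+Ct_*^{-c})(R_i+CNt_i^{-1/4}).
\]
So \eqref{onetrial} holds with $E_i=CNt_*^{-c}$, and Lemma~\ref{lem:stop} gives $\Delta\ge(2-o(1))\eps N$.

\subsection{The case $k=2$}\label{sec:low2}

Here the scales are close together, and we must avoid charging the same change of shift to many of them. Fix $\gamma\in(0,1/2)$ and put
\[
K:=(\log N)^{2-2\gamma},\qquad t_0:=\up N,\qquad t_i:=\up{t_{i-1}/K},\qquad t_i':=\up{t_{i-1}/\sqrt K}.
\]
Stop at the first $J$ with $t_{J+1}<t_*$. By \eqref{jumps}, for large $N$ and $1\le i\le J$,
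\begin{equation}\label{ratios}
2\le\frac{t_{i-1}}{t_i}\le K,\qquad t_i\le t_i'\le t_{i-1},\qquad\frac{t_{i-1}}{t_i'}\le\sqrt K,\qquad\frac{t_i'}{t_i}\le\chi(t_i')\sqrt K.
\end{equation}
By \eqref{product}, $t_i\le K^{-i}N^{1+o(1)}$ for $i\le\min\{J,2\log N/\log K\}$. Hence
\[
J\le(1+o(1))\frac{\log N}{\log K}=\frac{1+o(1)}{(1-\gamma)\eps}.
\]

Put $b_i:=\min\{N,4t_{i-1}\}$, and let $M_i$ consist of the points of $M$ with $1/b_i<r_1\le1/(4t_i)$. Together these are the points with $1/N<r_1\le1/(4t_J)$. Since $t_J<Kt_*$, Lemma~\ref{lem:most} shows that all but $o(N)$ points of $M$ have $r_2\le\eps^c$ and $r_1<1/(4t_J)$. All shifts in $M$ satisfy $|s|\le3\eps N$. So Lemma~\ref{lem:typical}(a), with a small value of its parameter, shows that only $o(N)$ of these points have $r_1\le1/N$. Thus the $M_i$ cover $N-o(N)$ points.

Let $Z_i$ be the sum of $1/r_1$ over the runs of $M_{\le i}$ that lie in $M_i$. By \eqref{linear} and \eqref{hulls},
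\[
\#\{p\in M_i:2\|D_2(p)\|\le v\}\le(v+1/t_*)(R_i+2Z_i).
\]
So \eqref{onetrial} will follow once we prove
\begin{equation}\label{Z}
\sum_{i=1}^JZ_i=o(N/\eps).
\end{equation}

Let $V_i$ be the total variation of the shift along $M_{\le i}$, so that $0=V_0\le V_1\le\dots\le V_J\le2\Delta$. Call a run of $M_{\le i}$ \emph{slow} if $r_1\le1/(4t_i')$, and \emph{fast} otherwise. By \eqref{best}, distinct shifts in $M_{\le i}$ differ by at least $t_i$, and distinct shifts of slow runs differ by at least $t_i'$.

There are at most $1+2\Delta/t_i$ fast runs. They contribute at most $b_i+8\Delta t_i'/t_i$ to $Z_i$.

The slow runs contain $M_{\le i-1}$, so the total variation $V'$ of the shift along them satisfies $V_{i-1}\le V'\le V_i$. At most $2\Delta/t_i'$ pairs of successive slow runs have different shifts. If two successive slow runs have the same shift, then a fast run lies between them, and the detour contributes at least $2t_i$ to $V_i-V'$. So the number of slow runs is at most
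\[
1+\frac{2\Delta}{t_i'}+\frac{V_i-V_{i-1}}{2t_i}.
\]
Each of them contributes at most $b_i\le4t_{i-1}$ to $Z_i$. Using \eqref{ratios}, we obtain
\[
Z_i\le2b_i+16\Delta\sqrt K\,\chi(t_i')+2K(V_i-V_{i-1}).
\]

The last term telescopes. Also $\sum_ib_i=O(N)$, because $t_1<N$ and the $t_i$ decrease geometrically. Each denominator occurs at most twice among the $t_i'$, so \eqref{jumps} gives
\[
\sum_iZ_i\le CN+\Delta(\log N)^{2-\gamma+o(1)}\le N(\log N)^{1-\gamma+o(1)}.
\]
This proves \eqref{Z}. Lemma~\ref{lem:stop} now gives $\Delta\ge(2-2\gamma-o(1))\eps N$, and we let $\gamma\downarrow0$.

\subsection{Proofs of Theorem~\ref{thm:skew} and Corollary~\ref{cor:pr}}

Propositions~\ref{prop:up2} and~\ref{prop:upk} give $\diam\le(2+o(1))\eps N$. Sections~\ref{sec:lowk} and~\ref{sec:low2} give $d_N(x,y)\ge(2-o(1))\eps N$ for every $x$ and almost every $y$. This proves Theorem~\ref{thm:skew}.

In particular, $N(k,m)$ is finite. Since $N(k,m)\ge m$, the theorem also gives $\lambda_k(N(k,m))\ge(2-o(1))m$ as $m\to\infty$, for each $k\ge3$. Suppose that a primitive recursive function $F(k,m)$ bounds $N(k,m)$. Then $F_0(m):=\max_{k\le m}F(k,m)$ is primitive recursive. Every such function is eventually dominated by a fixed level of the Ackermann hierarchy \cite{rose}. That is, for some $k\ge3$ we have $\lambda_k(F_0(m))\le m$ for all large $m$. This is a contradiction.\qed

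\section{Edit distance for rotations of nilmanifolds}\label{sec:nil}

We prove Theorem~\ref{thm:nil} by adapting Lemma~\ref{lem:trial} and verifying (P1)--(P4). Constants may now depend on $X$, $a$, and the coding.

\subsection{Notation and Diophantine conditions}

Fix a Euclidean norm on the Lie algebra $\fg$, and use the metric on $X$ induced by the corresponding right-invariant metric on $G$. Write $a=e^A$. Let $(\fg_i)$ be the lower central series, with $\fg_1=\fg$, and let $(\fz_i)$ be the upper central series, with $\fz_0=0$ and $\fz_k=\fg$. These ideals are rational, so $\Gamma$ projects to a lattice in each corresponding quotient of $G$. In a rational basis, the vectors of $\log\Gamma$ have bounded denominators. See \cite[Chapter 5]{cg} for these facts.

Write $\bar v$ for the image of $v$ in $\fg/\fg_2=\R^d$, in coordinates in which $\Gamma$ projects onto $\Z^d$. With $G_k=\exp\fg_k$, the torus $\K:=G_k/(G_k\cap\Gamma)$ acts on $X$ and commutes with $G$. We write it additively, and let $|\theta|$ be the distance from $\theta\in\K$ to $0$. Put
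\[
L_A(v):=[A,v]\quad(k=2),\qquad L_A(v):=[A,[A,v]]\bmod\fz_{k-3}\quad(k\ge3).
\]
Since $\fg/\fz_{k-3}$ has class exactly $3$ when $k\ge3$, the vector $L_A(v)$ depends only on $\bar A$ and $\bar v$. It does not vanish identically in $(A,v)$. For $k=2$ this is clear. For $k\ge3$, vanishing would make the triple bracket on $\fg/\fz_{k-3}$ alternating, hence zero by the Jacobi identity.

\begin{lemma}\label{lem:generic}
Almost every $A$ has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\|\nu\cdot\bar A\|\ge c|\nu|^{-C}$ for all nonzero $\nu\in\Z^d$.
\item For all large integers $s$, if $\bar v\in[-\frac12,\frac12]^d$ and $\bar v\equiv s\bar A\bmod\Z^d$, then $|L_A(v)|\ge c/(s\log^2s)$.
\item There is $W\in\fg_{k-1}$ with $|\nu([A,W])|\ge c|\nu|^{-C}$ for all nonzero $\nu$ in the dual lattice of $\K$.
\end{enumerate}
\end{lemma}

\begin{proof}
All three parts use the Borel--Cantelli lemma, and (a) is standard.

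For (b), some coordinate of $L_A(v)$ has the form $F(\bar A)\cdot\bar v$, where $F$ is a polynomial map with, say, $F_1\ne0$. Almost all of $\R^d$ is covered by countably many compact cubes on which $F_1$ does not vanish. Fix one. It meets $O(s^d)$ cells $\{u:su-z\in[-\frac12,\frac12]^d\}$ with $z\in\Z^d$. On the intersection with each cell, the first partial derivative of $u\mapsto F(u)\cdot(su-z)$ has modulus at least $cs$ when $s$ is large. So the subset of the cube on which this function has modulus at most $1/(s\log^2s)$ has measure $O(1/(s\log^2s))$, which is summable.

For (c), the bilinear form $\nu([A,W])$ on $\fg\times\fg_{k-1}$ has norm at least $c|\nu|$, because $[\fg,\fg_{k-1}]=\fg_k$. In a fixed ball, it has modulus at most $\delta$ on a set of measure $O(\sqrt\delta)$. Take $\delta=|\nu|^{-C}$, sum over $\nu$, and apply Fubini's theorem.
\end{proof}

Fix such an $A$. A theorem of Green and Tao \cite[Theorem 2.9]{gt} says that if the average of a function $F$ over an orbit segment of length $L$ differs from $\int F$ by more than $\delta\|F\|_{\mathrm{Lip}}$, where $0<\delta<1/2$, then some nonzero $\nu\in\Z^d$ satisfies $|\nu|\le C\delta^{-C}$ and $L\|\nu\cdot\bar A\|\le C\delta^{-C}$. By (a), the difference is therefore at most $CL^{-c}\|F\|_{\mathrm{Lip}}$. Applying this to bump functions gives the following.
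\begin{itemize}
\item[(E)] Each orbit segment of length $L$ is $CL^{-c}$-dense in $X$, and for every $\delta>0$ it visits $\partial_\delta$ at most $C(\delta+L^{-c})L$ times.
\end{itemize}

Choose $\delta_0\in(0,1/2)$ so small that $v\mapsto e^vz$ is injective on $\{|v|\le\delta_0\}$ for every $z\in X$. Require also that $|v|\le2\delta_0$ implies $\bar v\in[-\frac12,\frac12]^d$, and implies $\bar v\not\equiv s\bar A$ for the finitely many $s\ge1$ not covered by (b). Call $p=(n,m)$ \textbf{close} if $T^nx=e^vT^my$ for some $|v|\le\delta_0$, and write $v_p$ for this vector. Then
\begin{equation}\label{flow}
T^{n+h}x=e^{v(h)}T^{m+h}y,\qquad\text{where }v(h):=e^{h\,\mathrm{ad}A}v_p.
\end{equation}
The function $v(h)$ is a polynomial of degree less than $k$, and $v'(h)=[A,v(h)]$.

\begin{lemma}\label{lem:nilcode}
Suppose the coding is regular and has sufficiently small mesh. On a segment of length $L$ without mismatches, every point $p$ is close and $|v_p|\le CL^{-c}$.
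\end{lemma}

\begin{proof}
Take the mesh so small that two elements of $X$ with the same symbol differ by some $e^v$ with $|v|\le\delta_0/3$ and $|\Ad_av|\le\delta_0$. Then $v_{p+1}=\Ad_av_p$ along the segment. So the vectors $v_p$ are the values of one polynomial of degree less than $k$ at $L$ consecutive integers. We may assume $L$ is large. Since these values are bounded, successive ones differ by $O(1/L)$.

Fix $p$ with $w:=v_p\ne0$. Choose a positive integer $l$ with $\delta_0/3<l|w|\le\delta_0$. Then $\xi(e^{lw}z)\ne\xi(z)$ for all $z$. So the set $Y:=\{z:\xi(e^wz)\ne\xi(z)\}$ has measure at least $1/l\ge|w|$.

Take a subsegment of length $\lceil\sqrt L\rceil$ containing $p$. On it, the displacement is $w+O(L^{-1/2})$. By (E), for each $z\in Y$ it has a point $(n,m)$ with $T^my$ within $\rho$ of $z$ and $T^nx$ within $\rho$ of $e^wz$, where $\rho=CL^{-c}$. This point is not a mismatch, so $z$ or $e^wz$ lies in $\partial_{2\rho}$. Hence $Y$ has measure $O(\rho)$.
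\end{proof}

\subsection{Upper bound}

Put $\phi(N):=\diam/N$. We argue by induction on $k$, starting from $k=1$, where (E) and Lemma~\ref{lem:nilcode} still hold. In that case $T$ is an isometry, and the approach-and-follow argument of \cite{bp} applies: by (E), a shift of at most $\sqrt N$ brings the two orbits within $CN^{-c}$, and then $\phi(N)\le CN^{-c}$.

Let $k\ge2$. Fix a regular coding of small mesh on $X':=G/G_k\Gamma$, and let $\phi'$ be its normalized diameter. We claim that for a large constant $B$, the inequalities $\phi'(N)\le\ell^{-B}$ and $N\ge\ell^B$ imply
\begin{equation}\label{nilrec}
\phi(N)\le\Phi_*(\phi(\ell))+C\ell^{-c},\qquad\text{where }\Phi_*(u):=\int_\K\min\{C|\theta|,u\}\,d\theta.
\end{equation}

Put $w:=\ell^{-2}W$, with $W$ from Lemma~\ref{lem:generic}(c). On $X'$, the element $e^w$ commutes with $T$. Take an optimal matching for the images of $x$ and $e^wy$ in $X'$. Keep its maximal segments of length at least $\ell^{B/2}$, and cut them into segments of length $\ell^3$, discarding remainders. Then $N-O(N/\ell)$ points remain. At the first point $(n,m)$ of a remaining segment, Lemma~\ref{lem:nilcode} for $X'$ gives
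\[
T^nx=e^u\,e^w\,\theta\cdot T^my\qquad\text{with }|u|\le C\ell^{-cB}\text{ and }\theta\in\K.
\]
For $0\le h<\ell^3$ we have $\Ad_a^hw=w+h[A,w]$, and $|\Ad_a^hu|\le C/\ell$ if $B$ is large.

Split the segment into $\ell^2$ pieces of length $\ell$. On the $i$th piece, the two orbits stay within $|\theta_i|+C/\ell$ of each other, where $\theta_i:=\theta+(i/\ell)[A,W]$. By (E), this piece costs at most
\[
\ell\bigl(\min\{C|\theta_i|,\phi(\ell)\}+C\ell^{-c}\bigr).
\]
The $\theta_i$ follow a linear flow on $\K$ for time $\ell$, in steps of $1/\ell$. By Lemma~\ref{lem:generic}(c), the average of a character $\nu\ne0$ along this flow is $O(|\nu|^C/\ell)$. Fej\'er approximation then shows that the average over $i$ of the Lipschitz function $\min\{C|\theta_i|,\phi(\ell)\}$ is $\Phi_*(\phi(\ell))+O(\ell^{-c})$. This proves \eqref{nilrec}.

The function $\Phi_*$ is nondecreasing and $1$-Lipschitz, and $\Phi_*(u)\le u-cu^{1+\dim\K}$ on $[0,1]$. So $\Phi_*^{\circ J}(1)\le CJ^{-1/\dim\K}$.

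For $k=2$ we may take $\ell=\lfloor N^c\rfloor$ in \eqref{nilrec}, which lowers $\log\log N$ by $O(1)$. For $k\ge3$, the induction hypothesis allows $\ell=\lceil\lambda_{k-1}^{\circ3}(N)\rceil$, which lowers $\lambda_k(N)$ by at most $3$. We can thus iterate \eqref{nilrec} $J$ times, with $J=\lfloor c\log\log N\rfloor$ and $J=\lfloor\lambda_k(N)/6\rfloor$ respectively, while all lengths remain at least $e^J$. The errors add up to $O(Je^{-cJ})$, so
\begin{equation}\label{nilupper}
\phi(N)\le CJ^{-1/\dim\K}.
\end{equation}
This is the upper bound in Theorem~\ref{thm:nil}.

\subsection{Lower bound}

A displacement that commutes with $A$ causes no drift, so we define the $r_j$ through commutators. Let $|\cdot|_i$ be the quotient norm on $\fg/\fz_i$, and fix $\kappa>0$ with $\kappa\|\mathrm{ad}A\|\le1$. Define seminorms on $\fg$ by
\[
r_k(v):=|v|,\qquad r_j(v):=\kappa\,|[A,v]|_{k-j-1}\quad(2\le j<k),\qquad r_1(v):=\kappa\,r_2([A,v]).
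\]
Then $r_1\le\dots\le r_k$, and $r_1$ is a positive multiple of $|L_A|$. From now on we count only close points, and put $r_j(p):=r_j(v_p)$.

\begin{lemma}\label{lem:P}
Properties \textup{(P1)--(P4)} hold.
\end{lemma}

\begin{proof}
For close points $p,p'$ we have $\bar v_p-\bar v_{p'}\equiv(s(p)-s(p'))\bar A$. So (P1) follows from Lemma~\ref{lem:generic}(b) and the choice of $\delta_0$.

The seminorm $r_1$ is nonzero and vanishes on $\fg_2$. By the definition of $r_1$, the seminorm $r_2$ does not vanish on $\fg_2$. So $r_1$ and $r_2$ dominate two independent linear forms. For uniform $y$, the vector $v_p$ has bounded density, and (P4) follows.

For (P2) and (P3), we may assume $\sigma\le\eta$ and that $\eta$ is small. Call a close point \emph{counted} if $r_j\le\eta$ and $r_{j-1}\ge\sigma$. As in Lemma~\ref{lem:segment}, it suffices to find, for each counted $p$, a real $H\ge1$ such that $p+h$ is counted for at most $C\eta^cH$ integers $h\in[0,H)$. We need $H\le C/\sigma$ if $j=2$, and $H\le C/\sigma^2$ otherwise.

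We use the Markov and Remez inequalities \cite[Section 5.1]{be} in the following form. If $f$ is a vector polynomial of degree less than $k$ and $\max_{[0,H]}|f|=\mu>0$, then $|f'(0)|\le C\mu/H$, and $|f(h)|\le\zeta\mu$ for at most $C\zeta^{1/k}H+C$ integers $h\in[0,H]$. Let $v(h)$ be as in \eqref{flow}.

\medskip
\noindent\textbf{Case 1: $j=k$.} Here $|v(0)|\le\eta$ and $\kappa|v'(0)|\ge\sigma$. Let $H$ be the first positive time with $|v(H)|=\delta_0$. Then $c\eta^{-1/k}\le H\le C/\sigma$. For integers $0\le h<H$ we have $v_{p+h}=v(h)$, so at most $C\eta^{1/k}H$ of the points $p+h$ are counted.

\medskip
\noindent\textbf{Case 2: $2\le j<k$.} Pass to the quotient by $\fz_{k-j-1}$, and let $|\cdot|_*$ be the norm modulo the center of this quotient. Then $r_j(p)=\kappa|v'(0)|$. Also $r_{j-1}(p)$ equals $\kappa|v'(0)|_*$ if $j\ge3$, and $\kappa^2|v''(0)|$ if $j=2$.

Put $Q:=\eta^{-b}$ for a small constant $b\in(0,1)$. Let $H$ be the first positive time at which
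\[
|v(H)|_*=Q\qquad\text{or}\qquad|v'(H)|=\sqrt\eta.
\]
Since $|v'(h)|\le C\eta(1+h)^k$, we have $H\ge c\eta^{-1/(2k+2)}$. Markov's inequality gives $H\le CQ/\sigma\le C/\sigma^2$ if $j\ge3$, and $H\le C/\sigma$ if $j=2$.

Suppose that $p+h$ is counted, where $0\le h<H$, and put $w:=v_{p+h}$. We claim that $v(h)-w$ is central. Write $T^{m+h}y=g\Gamma$ with $g$ in a fixed compact set. By \eqref{flow}, $\log(e^{-w}e^{v(h)})=\Ad_gY$ for some $Y\in\log\Gamma$. Expand the left side by the Baker--Campbell--Hausdorff formula, and apply the derivation $\mathrm{ad}A$ to it. Each resulting term contains $[A,w]$ or $[A,v(h)]$, and its other entries matter only modulo the center. Therefore
\begin{equation}\label{Y}
|Y|_*\le CQ^k,\qquad\bigl|[\Ad_g^{-1}A,Y]\bigr|\le CQ^k\sqrt\eta.
\end{equation}

Assume that $Y$ is not central, and take the least $i$ such that $Y$ lies in the image of $\fz_i$. Then $i-2\ge k-j-1$. The linear map $u\mapsto[u,Y]\bmod\fz_{i-2}$ is nonzero, and it vanishes on $\fg_2$ by the Jacobi identity. Its matrix is rational, with bounded denominators and entries $O(Q^k)$. Since $\Ad_g^{-1}A\equiv A\bmod\fg_2$, Lemma~\ref{lem:generic}(a) gives $|[\Ad_g^{-1}A,Y]|\ge cQ^{-C}$. For small $b$ and $\eta$, this contradicts \eqref{Y}. So $Y$ is central and $v(h)=w+Y$, as claimed.

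It follows that $|v(h)|_*\le1$ and $|v'(h)|\le\eta/\kappa$ whenever $p+h$ is counted and $0\le h<H$. Apply the Remez inequality to whichever polynomial reaches its threshold at time $H$. It shows that there are at most $C\eta^cH$ such $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nil}]
The upper bound is \eqref{nilupper}. By Lemma~\ref{lem:P}, Proposition~\ref{prop:ladder} and Lemma~\ref{lem:typical} hold for close points. Fix $x,y$ as in the latter, and let $M$ be an optimal matching. By Lemma~\ref{lem:nilcode}, its points are close and \eqref{mean} holds.

Put $\eta:=\lambda_k(N)^{-B}$ for a large constant $B$. We claim that only $o(N)$ points of $M$ have $r_k\le\eta$. For $k=2$ this is Lemma~\ref{lem:typical}(b). For $k\ge3$, put $t:=N^{4^{-k}}$. Proposition~\ref{prop:ladder} handles the points with $r_{k-1}\ge1/t$. The others have $r_2<1/t$, and Lemma~\ref{lem:typical}(b) handles them.

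Since $|M|=N-o(N)$, we conclude that $\sum_{p\in M}r_k(p)\ge\eta N/2$ for large $N$. Comparison with \eqref{mean} gives $d_N(x,y)\ge N\lambda_k(N)^{-C}$.
\end{proof}

\section{Open problems}\label{sec:open}

\noindent\textbf{The exact order for nilrotations.}
For $k\ge3$, \eqref{nilupper} gives $\diam\le CN\lambda_k(N)^{-1/\dim G_k}$. Is this the true order? In class $2$, which features of $G$ decide between powers of $\log N$ and powers of $\log\log N$?

\medskip
\noindent\textbf{Well approximable rotations.}
Our lower bounds need the separation of shifts in (P1), which fails when $\alpha$ has very large partial quotients. What are the edit-distance exponents of the skew shift when the irrationality exponent of $\alpha$ exceeds $2$?

\medskip
\noindent\textbf{Unipotent flows.}
The loosely Kronecker unipotent flows on quotients of semisimple groups are identified in \cite{kvw}, and they include the horocycle flow. How fast does edit distance grow for them?

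\end{document}
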